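\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Hn}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Smooth free boundaries for the monopolist's problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a partial $C^\infty$ regularity theorem, in every dimension, for the free boundary between bunched and individually served consumers in the Rochet--Chon\'e model. For almost every product whose bunch ends inside the type space, three properties of the endpoint are equivalent: the Laplacian of the indirect utility jumps there; it is touched by a ball of individually served consumers; the free boundary, the bunches and the price menu are smooth nearby. The proof rests on an elliptic system hidden in the first order conditions and on a Caccioppoli inequality obtained from a martingale coupling. An example shows that the smooth case occurs in each dimension. On analytic planar domains we show that the exceptional bunches have zero area, which is the analytic case of a conjecture of McCann, Rankin and Zhang.
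\end{abstract}
\maketitle

A monopolist who cannot observe her customers' tastes serves some of them individually and induces others to pool on a common product. Rochet and Chon\'e \cite{RC} discovered that this pooling, called bunching, is typical once tastes have several dimensions. The interface between the two groups of consumers is a free boundary, and solving the model largely means understanding it. In this article we prove a smoothness theorem for this interface in all dimensions.

The consumers' indirect utility $u$ minimizes a Dirichlet type energy among nonnegative convex functions. It is $C^1$ in the interior \cite{RC,CLR} and in fact locally $C^{1,1}$. The latter is due to Caffarelli and Lions and, for general preferences, to McCann, Rankin and Zhang \cite{MRZ1}. Second derivatives can jump, so any further regularity must be piecewise.

Apart from the boundary of the set of excluded consumers, which is convex, the interface has so far been analyzed only in the plane. There McCann, Rankin and Zhang \cite{MRZ2} showed that near what they call a tame point $u$ solves an obstacle problem, the obstacle being the extension of $u$ along the bunches. Chen, Figalli and Zhang \cite{CFZ} proved that the tame free boundary is a $C^1$ curve. Combined with work of McCann, O'Brien and Rankin \cite{MOR}, this makes it smooth off a closed nowhere dense set.

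These results use that planar bunches form a one parameter family, whose first order conditions are ordinary differential equations. In dimension three and higher the first order conditions are a fully nonlinear system of partial differential equations, for which we know no maximum principle. Moreover a one dimensional bunch might be approached by much shorter bunches, or by bunches of higher dimension, and $Du$ is not known to be continuous up to the fixed boundary. So it is not clear even where the system holds.

Our argument has two new ingredients. The first is that the inequalities expressing optimality make the system strongly elliptic. The second is a Caccioppoli inequality in thin tubes around a bunch, which needs no information on the neighboring bunches beyond flatness of $u$. To prove it we cut off, along the martingale coupling behind Rochet and Chon\'e's sweeping, the difference between $u$ and a ruled comparison function. We then improve flatness by compactness, as in the partial regularity theory of Evans \cite{Ev}. As in De Philippis and Figalli's work on optimal maps \cite{DF}, the iteration starts from Alexandrov's theorem. Once the bunches are organized, we use the obstacle problem of \cite{MRZ2}.

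Section \ref{s:set} states our results. Section \ref{s:simple} treats smooth families of bunches, where the ellipticity is easiest to see. After background material in Section \ref{s:back}, we prove the main theorem in Sections \ref{s:main} and \ref{s:key}. Section \ref{s:ex} contains the example and the planar result.

\section{Setting and statement of results}\label{s:set}

\subsection{Economic model}
Consumers $x$ are uniformly distributed on $\Omega\subset\R^n$. The product $y\in\R^n$ costs the monopolist $|y|^2/2$, and she offers it at a price $v(y)$, with $v(0)=0$. Consumer $x$ obtains the utility $u(x)=\sup_y\,[x\cdot y-v(y)]$ by buying $y=Du(x)$. The set $Du(\Omega)$ is the \emph{product line}, and on it $v$ is the Legendre transform of $u$. Maximizing profit amounts to minimizing
\[
L[u]=\int_\Omega \Big(\tfrac12|Du-x|^2+u\Big)\,dx
\]
over nonnegative convex functions.

\subsection{Mathematical formulation}
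Let $n\ge2$ and $d=n-1$. Let $\Omega\subset\R^n$ be bounded, open and convex, with $\partial\Omega$ of class $C^\infty$ outside a closed $\Hn^{d}$-null set. Smooth domains and polytopes qualify. We write $\nu$ for the outer normal and $u$ for the unique minimizer. We use that $u\in C^{1,1}_{\rm loc}(\Omega)$ \cite{MRZ1}, and Chon\'e's bound $|Du|\le2\sup_\Omega|x|$ \cite[Lemma A.1]{MRZ2}.

For $y\in Du(\Omega)$ let $\ell_y$ be the affine support of $u$ with slope $y$. The \emph{leaf} of $y$ is the convex set $K_y=\{x\in\overline\Omega: u=\ell_y\}$. The \emph{customization region} $\Cu$ consists of those $x\in\Omega$ whose leaf is $\{x\}$, and the \emph{free boundary} is $\Omega\cap\partial\Cu$. The \emph{bunched products} form the set $\Sigma=Du(\Omega\setminus\Cu)$. It is covered by countably many Lipschitz hypersurfaces, and ``almost every product'' refers to $\Hn^d$ on $\Sigma$.

A leaf which is a segment is a \emph{ray}, and an endpoint of a ray lying in $\Omega$ is a \emph{tip}. One has $\Delta u=n+1$ in $\Cu$. By Lemma \ref{l:good}, for almost every $y\in\Sigma$ the leaf is a ray with at most one tip, and $u$ is twice differentiable on its relative interior. If there is a tip $x_1$, the \emph{jump}
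\[
j(y)=n+1-\lim_{K_y\ni x\to x_1}\Delta u(x)
\]
exists and is nonnegative.

\begin{definition}
A ray with tip $x_1$ is \emph{regular} if it has a neighborhood in $\overline\Omega$ which a $C^\infty$ hypersurface $M\ni x_1$ divides into two parts, as follows. One part lies in $\Cu$. The other is smoothly foliated by rays, which start on $\partial\Omega$, have their tips on $M$ and are transversal to $M$. On each part $u$ is $C^\infty$ up to $M$ and up to $\partial\Omega$.
\end{definition}

\begin{theorem}\label{t:main}
For almost every $y\in\Sigma$ the leaf $K_y$ is a ray. For almost every $y$ whose ray has a tip $x_1$, the following are equivalent.
\begin{enumerate}[(i)]
\item $j(y)\neq0$.
\item $\Cu$ contains an open ball with $x_1$ on its boundary.
\item $K_y$ is regular.
\end{enumerate}
When they hold, the product line is near $y$ a domain with $C^\infty$ boundary $\Sigma$, on which the price menu is $C^\infty$ up to the boundary.
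\end{theorem}

Thus at almost every tip the free boundary is either $C^\infty$ nearby or fails even a one sided curvature bound, and the jump decides which. The first alternative does occur.

\begin{theorem}\label{t:ex}
For every $n\ge3$ there is a domain $\Omega$ for which regular rays exist, and hence fill an open set.
\end{theorem}

Following \cite{MRZ2}, call a ray $K_y$ \emph{stray} if $(y-x_0)\cdot\nu(x_0)=0$ at each of its endpoints $x_0\in\partial\Omega$. It is conjectured there that stray rays have zero area in every convex planar domain.

\begin{theorem}\label{t:plane}
Let $n=2$. Almost every ray with a tip is either regular or stray. If $\partial\Omega$ is a real analytic curve, then the union of the stray rays has zero area, and almost every ray with a tip is regular.
\end{theorem}

\begin{remark}
Theorem \ref{t:main} is a partial regularity result. The discarded null set of products includes those whose leaves have dimension two or more, and such leaves may contain a positive volume of consumers. Except in Theorem \ref{t:plane}, we do not decide whether $j$ can vanish on a set of positive measure.
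\end{remark}

\section{The simplest case; smooth families of rays}\label{s:simple}

The first variation of $L$ at a Lipschitz convex function $q$ is the measure
\begin{equation}\label{e:sigma}
\sigma_q=(n+1-\Delta q)\,dx+(Dq-x)\cdot\nu\,d\Hn^d|_{\partial\Omega},
\end{equation}
so that $\int\zeta\,d\sigma_q=\int_\Omega[(Dq-x)\cdot D\zeta+\zeta]\,dx$ for Lipschitz $\zeta$. We compute it when $q$ is ruled.

Write $x=(t,x')\in\R\times\R^d$, and let $I$ be a compact interval. A \emph{generator} is a $C^2$ function
\[
\Phi(t,p)=\phi_0(p)+t\phi_1(p)\quad\text{with}\quad C^{-1}\le A:=D_p^2\Phi\le C\quad\text{on }I\times\R^d .
\]
It defines the convex function $q=q_\Phi=\sup_p\,[p\cdot x'-\Phi(t,p)]$ on $I\times\R^d$. The map $P=D_{x'}q$ inverts $x'=D_p\Phi(t,p)$, and $Dq=(-\phi_1(P),P)$. Thus $q$ is affine on each line $\{P=p\}$, whose direction is $e=(1,\xi)$ with $\xi=D\phi_1(p)$. Differentiation gives
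\begin{equation}\label{e:hess}
DP\,\dot x=A^{-1}(\dot x'-\dot t\,\xi),\qquad D^2q(\dot x,\dot x)=A\,(DP\,\dot x)\cdot(DP\,\dot x).
\end{equation}
Consequently
\[
g:=n+1-\Delta q=n+1-\tr(GA^{-1}),\qquad G={\rm Id}+\xi\otimes\xi .
\]
Since $A$ is affine in $t$, the function $g$ is concave along each line.

Suppose the line $\{P=p\}$ enters $\Omega$ at time $t=a(p)$, through a smooth point of $\partial\Omega$, and is still in $\Omega$ at time $R$. By the area formula, $\sigma_q$ disintegrates over $dp$ into the measures
\begin{equation}\label{e:m}
m=g\det A\,dt|_{[a,R]}+N\det A(a)\,\delta_a,\qquad N=\frac{(Dq-x)\cdot\nu}{|\nu\cdot e|}\Big|_{t=a}.
\end{equation}
We often identify $[a,R]$ with $[0,1]$ through $t=a+s(R-a)$. Then $m$ has a bounded density with respect to $\lambda=ds+\delta_0$. This density is a smooth function of $s$, $R$, $p$, $\phi_1$, $D\phi_0$, $D\phi_1$ and the affine matrix function $A$. Let $m'[H]$ be its derivative with respect to $A$ in the direction $H$, and let $\Pi$ be the $L^2(ds)$ projection onto affine functions of $s$.

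Along the rays of the minimizer, $m$ will be nonnegative on convex functions. In particular it annihilates $1$ and $s$. Once the length $R(p)$ is known, these are two second order equations for $\phi_0$ and $\phi_1$. Part (iii) below says that they are strongly elliptic.

\begin{lemma}\label{l:ell}
Suppose $\int\beta\,dm\ge0$ for all convex $\beta$.
\begin{enumerate}[(i)]
\item We have $g(R)\ge0$, and if $g(R)=0$ then $g_t(R)\le0$.
\item If $g(R)>0$ there is $c>0$ such that $\int\beta\,dm\ge c\|\beta-\Pi\beta\|_{L^1(\lambda)}$ for all Lipschitz convex $\beta$.
\item There is $c>0$ such that $\int\ell\,dm'[\ell\,\omega\otimes\omega]\ge c|\omega|^2\int\ell^2ds$ for all affine $\ell$ and all $\omega\in\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mu(\tau)=\int(t-\tau)_+\,dm(t)$ is nonnegative on $[a,R]$. It satisfies $\mu''=g\det A$ and $\mu(a)=\mu(R)=\mu'(R)=0$. This gives (i).

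If $g(R)>0$, then by concavity $g$ is negative on an initial interval and positive afterwards. So $\mu$ is first concave and then convex, and $\mu(\tau)\ge c(\tau-a)(R-\tau)^2$. The $L^1(\lambda)$ distance from $(t-\tau)_+$ to the affine functions is at most $C(\tau-a)(R-\tau)^2$. Superposition gives (ii).

For (iii), differentiate \eqref{e:m} to find
\[
\int\ell\,dm'[\ell\,\omega\otimes\omega]=\int\ell^2A^{-1}\omega\cdot\omega\,dm+\int_a^R\ell^2\,GA^{-1}\omega\cdot A^{-1}\omega\,\det A\,dt .
\]
The function $\ell^2A^{-1}\omega\cdot\omega=\sup_{\zeta\in\R^d}[2\ell\,\omega\cdot\zeta-A\zeta\cdot\zeta]$ is convex in $t$. So the first integral is nonnegative, and the second gives the claim.
\end{proof}

\section{Background material: sweeping and good rays}\label{s:back}

Put $\sigma=\sigma_u$, with the inner trace of $Du$ used on $\partial\Omega$. An \emph{affine segment} is a nondegenerate segment in $\overline\Omega$ along which $u$ is affine. If it meets $\Omega$, it lies in a leaf. We will also use that $K_{\bar y}$ lies in any given neighborhood of $K_y$ when $\bar y$ is close to $y$.

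The next lemma is a form of Rochet and Chon\'e's sweeping conditions \cite{RC}; parts (ii) and (iii) are in \cite{MRZ2}. It is proved in the appendix, together with Lemma \ref{l:good}.

\begin{lemma}[Sweeping]\label{l:sweep}
\begin{enumerate}[(i)]
\item There are a point $x_*\in\{u=0\}$ and a measure $\pi$ on $\overline\Omega\times\overline\Omega$ with marginals $\sigma^-+|\Omega|\delta_{x_*}$ and $\sigma^+$, with the following property. Almost every conditional measure $\pi_x$ has barycenter $x$, and is concentrated on $\{u=\ell\}$ for every support $\ell$ of $u$ at $x$.
\item On $\partial\Omega$ we have $0\le\sigma\le C\Hn^d$, and in $\Omega$ we have $\sigma\le(n+1)\,dx$.
\item The set $\Cu$ is open and $\Delta u=n+1$ there. If $0\ne y\in\Sigma$, then $K_y$ meets $\partial\Omega$.
\end{enumerate}
\end{lemma}

In particular, for $\pi$-almost every $(x,\bar x)$ either $x=\bar x$ or $[x,\bar x]$ is an affine segment. For bounded Borel $\zeta$ with $\zeta(x_*)=0$,
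\begin{equation}\label{e:pi}
\int\zeta\,d\sigma=\int[\zeta(\bar x)-\zeta(x)]\,d\pi(x,\bar x).
\end{equation}

Choose one of the coordinates $\pm x^i$ as $t$, and choose rationals $t_1<t_2$. Let
\[
u^*(t,p)=\max\{p\cdot x'-u(t,x'):(t,x')\in\overline\Omega\},
\]
which is convex in $p$ and concave in $t$. The associated \emph{chart} is the function $\Phi^u=\phi_0^u+t\phi_1^u$ which agrees with $u^*$ at $t_1$ and $t_2$. There are countably many charts.

\begin{lemma}[Good rays]\label{l:good}
For almost every $y\in\Sigma$ there are a chart, a point $p_*$ with $y=(-\phi^u_1(p_*),p_*)$, and numbers $a_*<t_1<t_2<b$ as follows. The chart has a second order Taylor polynomial $\Phi_*$ at $p_*$, which is a generator on an interval $I$ containing $[a_*,b]$ in its interior. Mark by a star the objects attached to $\Phi_*$.
\begin{enumerate}[(i)]
\item $K_y=\{P_*=p_*,\ a_*\le t\le b\}$ and $x_*\notin K_y$. The end $t=a_*$ lies on $\partial\Omega$. Near each end lying on it, $\partial\Omega$ is smooth.
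\item For each $b'<b$ we have $u-q_*=o(|P_*-p_*|^2)$ as $P_*\to p_*$, uniformly on $\overline\Omega\cap\{t\in I,\ t\le b'\}$.
\item The measure $m_*$ given by \eqref{e:m} with $R=b$ is nonnegative on convex functions. If there is no tip, $m_*$ includes the analogous atom at $b$.
\item Every affine segment meeting $K_y$ lies in $K_y$.
\end{enumerate}
\end{lemma}

We call such rays \emph{good}. For a good ray with a tip, $j(y)=g_*(b)$. The last tool says that where $u$ is close to a ruled function, its affine segments follow the rulings.

\begin{lemma}\label{l:seg}
Let $\Phi$ be a generator. For $x,\bar x\in I\times\R^d$,
\begin{equation}\label{e:breg}
q(\bar x)-q(x)-Dq(x)\cdot(\bar x-x)\ge c|P(\bar x)-P(x)|^2 .
\end{equation}
Suppose $[x,\bar x]$ is an affine segment, and $|u-q|\le\kappa r^2$ on a subsegment of at least a quarter of its length. Then $\osc P\le C\sqrt\kappa\,r$ and $|u-q|\le C\kappa r^2$ on $[x,\bar x]$.
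\end{lemma}

\begin{proof}
Parametrize the segment affinely by $[0,1]$. By \eqref{e:hess}, the derivative of $A\dot P$ is $-\dot t\,D^2\phi_1\dot P$. By Gronwall's inequality the values of $|\dot P|$ along the segment are comparable to each other. Since $\ddot q=A\dot P\cdot\dot P$, we obtain \eqref{e:breg}. Under the further hypothesis, $\ddot q\le C\kappa r^2$ somewhere on the subsegment, and hence everywhere. Both conclusions follow.
\end{proof}

\section{Proof of Theorem \ref{t:main} assuming a key lemma}\label{s:main}

Fix a good ray $K_y$ with a tip and with $j(y)>0$. Constants may depend on $\Omega$, $u$ and this ray. Put $t_*=(a_*+b)/2$. For $\Phi$ near $\Phi_*$, $p_0$ near $p_*$ and small $r$, define the tubes
\[
T_r=\{x\in\overline\Omega:\ t\in I,\ t\le b+\tau,\ |P-p_0|<r\},\qquad T_r^R=T_r\cap\{t\le R\}.
\]
Here $\tau>0$ is so small that the line $\{P_*=p_*\}$ lies in $\Omega\setminus\{x_*\}$ for $a_*<t\le b+\tau$, and that $g_*>0$ on $[b-\tau,b+\tau]$. We also require the following for the tubes of $(\Phi_*,p_*)$, as $r\to0$:
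\begin{equation}\label{e:init}
\osc P_*=o(r)\ \text{ and }\ t\le b+o(1)\quad\text{on affine segments meeting }T_r .
\end{equation}

To arrange \eqref{e:init}, consider first a nontrivial leaf $K$ meeting $T_r\cap\{t\ge t_*\}$. When $\tau$ and $r$ are small, $K$ is close to $K_y$ and contains a point $x_0\in\partial\Omega$. At least a quarter of each segment of $K$ issuing from $x_0$ lies in $\{t\le t_*\}$. Let $\bar r$ be the maximum of $|P_*-p_*|$ on $K\cap\{t\le t_*\}$. Lemmas \ref{l:good}(ii) and \ref{l:seg} give $\osc_KP_*=o(\bar r)$, so $\bar r\le2r$ if $\tau$ is small. Then the product of $K$ tends to $y$ as $r\to0$, which gives the bound on $t$. A general affine segment meeting $T_r\cap\{t\le t_*\}$ has $\osc P_*=o(r)$ for as long as $t\le t_*$, by the same two lemmas and continuity. If it goes further, it lies in a leaf of the kind just treated.

Given $R$ near $b$, we use on $T_r^R$ the coordinates $(s,z)\in[0,1]\times B_1$ defined by
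\[
P=p=p_0+rz,\qquad t=a(p)+s(R-a(p)).
\]
Let $m_z$ be the measure \eqref{e:m} on the line with label $z$. Put
\[
w=u-q_\Phi,\qquad W(s,z)=r^{-2}w,\qquad \|W\|_\rho^2=\int_{B_\rho}\int W^2\,d\lambda\,dz .
\]
Note that $W$ is convex in $s$. For $\Phi$ a quadratic polynomial in $p$ and $R\le S$, consider these conditions on $(\Phi,p_0,r,R,S)$.
\begin{enumerate}[(F1)]
\item The coefficients of $\Phi-\Phi_*$, and $|p_0-p_*|$, $|R-b|$, $|S-b|$, are at most $\delta$.
\item $|w|\le\delta r^2$ on $T_r^R$.
\item Every affine segment meeting $T_{r/2}$ lies in $T^S_{3r/4}$.
\item $\|W\|_1+|\int dm_0|+|\int s\,dm_0|\le\epsilon$, and $S-R+\sqrt r\le\epsilon^3$.
\end{enumerate}
Informally, $u$ is nearly ruled up to the level $R$, and no bunching occurs beyond the level $S$.

\begin{lemma}[Improvement of flatness]\label{l:key}
There are $\delta,\epsilon_0,\theta,c_1\in(0,1/2)$ and $C$ with the following property. If (F1)--(F4) hold with $\epsilon\le\epsilon_0$, then some $(\tilde\Phi,p_0,\theta r,\tilde R,\tilde S)$ satisfies (F2)--(F4) with $(1-c_1)\epsilon$ in place of $\epsilon$. Moreover $R-r\le\tilde R\le\tilde S\le S$, and
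\[
|\tilde\Phi-\Phi|\le C\epsilon r^2\ \text{ on }I\times B_r(p_0),\qquad |u-q_{\tilde\Phi}|\le C\epsilon^{2/(d+2)}r^2\ \text{ on }T^{\tilde R}_{\theta r}(\tilde\Phi).
\]
\end{lemma}

We also need two facts about the obstacle problem $\Delta\hat w=f1_{\{\hat w>0\}}$, with $0\le\hat w\in C^{1,1}$ and $f$ positive and H\"older continuous.
\begin{enumerate}[(O1)]
\item The free boundary consists of a relatively open regular part, which is a $C^{1,\alpha'}$ hypersurface for some $\alpha'>0$, and a singular part. The singular part is covered by countably many $C^1$ hypersurfaces, and $\{\hat w=0\}$ has density zero at its points \cite{Caf,FGS}.
\item If $f\in C^{k,\alpha}$ with $k\ge1$, the regular part is $C^{k+1,\alpha}$. If $f\in C^\infty$, then $\hat w$ is $C^\infty$ up to it from the side $\{\hat w>0\}$ \cite{KN}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:main}]
The first assertion is part of Lemma \ref{l:good}, and (iii) clearly implies (ii). Steps 1--3 show that (i) implies (iii) almost everywhere. Step 4 shows that (ii) implies (i) for every good ray.

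\emph{Step 1. (Nearby leaves are rays)} Take $\epsilon$ small, $R=b-\epsilon^3/4$, $S=b+\epsilon^3/4$, and then $r_0$ small. By Lemma \ref{l:good} and \eqref{e:init}, $(\Phi_*,p_0,r_0,R,S)$ satisfies (F1)--(F4) for every $p_0\in B_{r_0}(p_*)$.

Iterate Lemma \ref{l:key}, with $r_k=\theta^kr_0$ and $\epsilon_k=(1-c_1)^k\epsilon$. The total change in $\Phi$, $R$ and $S$ is $O(\epsilon)$, so (F1) persists. The polynomials converge to some $\Phi_{p_0}$, and $R_k$ and $S_k$ have a common limit $R(p_0)$. For some $\alpha\in(0,1)$, uniformly in $p_0$, we have $S_k-R(p_0)\le Cr_k^\alpha$ and
\begin{equation}\label{e:camp}
|u-q_{\Phi_{p_0}}|\le Cr_k^{2+\alpha}\quad\text{on }T^{R_k}_{r_k/2}(\Phi_{p_0}).
\end{equation}
Hence $u$ agrees to first order with $q_{\Phi_{p_0}}$ on the central line, for $a(p_0)<t<R(p_0)$. By (F3) at all scales, the closure of this segment is an entire leaf. By (F4), its measure \eqref{e:m} annihilates affine functions.

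Take Legendre transforms of \eqref{e:camp} at the levels $t_1$ and $t_2$. We find $\Phi^u-\Phi_{p_0}=O(|p-p_0|^{2+\alpha})$ for every $p_0$. So $\Phi^u\in C^{2,\alpha}$ near $p_*$, with Taylor polynomials $\Phi_{p_0}$. If $|p-p_0|\le r_k/4$, the ray labeled $p$ meets $T_{r_k/2}$, and (F3) gives $R(p)\le S_k\le R(p_0)+Cr_k^\alpha$. By symmetry $R\in C^{0,\alpha}$.

\emph{Step 2. (The obstacle problem)} Near $K_y$, let $\tilde u\in C^{2,\alpha}$ be the ruled function generated by $\Phi^u$, with its map $P$. On each line $\{P=p\}$, the function $\tilde u$ coincides with the support of $u$ along the ray labeled $p$. So $\hat w=u-\tilde u$ is nonnegative and vanishes exactly on $\{t\le R(P)\}$.

A nontrivial leaf through a point near $x_1$ stays near $K_y$ and reaches $\partial\Omega$. It therefore crosses the level $t_1$ on one of our rays, and equals that ray. Thus $\{\hat w>0\}\subset\Cu$, and near $x_1$
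\[
\Delta\hat w=f1_{\{\hat w>0\}},\qquad f=n+1-\Delta\tilde u\in C^{0,\alpha},\qquad f>0 .
\]

By (O1), the graph $\{t=R(P)\}$ is covered by countably many $C^1$ hypersurfaces $M_i$. By Sard's theorem for $P|_{M_i}$, for almost every $p$ the tip lies on some $M_i$ which is transversal to the ray. By Lebesgue's density theorem, we may further assume that $R$ agrees, on a set of density one at $p$, with the $C^1$ function describing $M_i$. At such a tip $\{\hat w=0\}$ has density $1/2$. So the tip is a regular point, and the tangent plane there is that of $M_i$. Hence $R\in C^{1,\alpha'}$ near $p$, for some $\alpha'>0$.

\emph{Step 3. (Higher regularity)} The pair $(\phi_0^u,\phi_1^u)\in C^{2,\alpha}$ solves the system $\int dm=\int s\,dm=0$, which depends smoothly on its second order jet and on $R(p)$. By Lemma \ref{l:ell}(iii) and (F1), with $\delta$ small, the linearized system satisfies the Legendre--Hadamard condition.

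Work near a point $p$ as in Step 2. If $R\in C^{k,\alpha'}$ with $k\ge1$, Schauder estimates for difference quotients give $\Phi^u\in C^{k+2,\alpha'}$. Then $f\in C^{k,\alpha'}$, and (O2) with transversality gives $R\in C^{k+1,\alpha'}$. So $R$, $\tilde u$ and $\hat w$ are smooth, and the ray labeled $p$ is regular. In each chart, countably many of the neighborhoods from Step 1 cover the good rays with $j>0$. Hence (i) implies (iii) almost everywhere.

At the tip of such a ray let $\mathbf n$ be the unit normal to $M$. From the side of $\Cu$ we have $D^2u=D^2\tilde u+f\,\mathbf n\otimes\mathbf n$, which is positive definite by transversality. So $Du$ maps a closed one sided neighborhood of the tip diffeomorphically onto a one sided neighborhood of the product. Any other consumer who buys a nearby product lies on one of the rays. This proves the last assertion of the theorem.

\emph{Step 4. (No jump, no ball)} Consider a good ray with tip $x_1$ and $g_*(b)=0$. Suppose a ball in $\Cu$ touches $x_1$, with inner normal $\mathbf n$. Let $\mathbb H=\{x\cdot\mathbf n>0\}$.

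By Lemma \ref{l:good}(ii) and convexity along the lines of $q_*$, the function $w=u-q_*$ satisfies $w\ge-o(|x-x_1|^2)$. It is $C^{1,1}$ and vanishes to first order at $x_1$. Any limit of $\rho^{-2}w(x_1+\rho x)$ as $\rho\to0$ is therefore nonnegative, has zero value and gradient at $0$, and is harmonic in $\mathbb H$. By Hopf's lemma it vanishes in $\mathbb H$. Thus
\begin{equation}\label{e:nt}
Dw(x_1+\rho x)=o(\rho)\quad\text{locally uniformly in }\mathbb H .
\end{equation}

Let $e=(1,\xi)$ be the direction of the ray and put $V=\partial_eu-y\cdot e$. Concavity of $u^*$ in $t$ gives $u_t\ge-\phi_1^u(D_{x'}u)$ where $t\ge t_2$. With $\bar p=D_{x'}u-p_*$, this reads
\begin{equation}\label{e:V}
V\ge-\tfrac12D^2\phi_1^u(p_*)\,\bar p\cdot\bar p-o(|\bar p|^2)\ge-C|x-x_1|^2 .
\end{equation}
In the ball $V$ is harmonic. By \eqref{e:nt} and $D^2q_*\,e=0$, we have $V(x_1+s\mathbf n)=o(s)$. Apply Harnack's inequality to the nonnegative harmonic function
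\[
V+C|x-x_1|^2+C(\rho^2-|x-x_1-\rho\mathbf n|^2)\quad\text{on }B_\rho(x_1+\rho\mathbf n).
\]
It gives $c(s/\rho)V(x_1+\rho\mathbf n)\le o(s)+C\rho s$. Letting $s\to0$, we get $V(x_1+\rho\mathbf n)\le C\rho^2$.

Along a subsequence, $\rho^{-2}V(x_1+\rho x)$ therefore converges in $\mathbb H$ to a harmonic function $H$ with $H(s\mathbf n)\le Cs^2$. By \eqref{e:nt} and \eqref{e:V},
\[
H\ge H_0:=-\tfrac12D^2\phi_1^u(p_*)\,(DP_*(x_1)x)\cdot(DP_*(x_1)x).
\]
From \eqref{e:hess} we compute $\Delta H_0=-\partial_tg_*(b)$, which is nonnegative by Lemma \ref{l:ell}(i). So $H-H_0$ is nonnegative, superharmonic, and $O(s^2)$ along the normal. Hopf's lemma gives $H=H_0$, and hence $\partial_eH=0$.

On the other hand $\partial_eV=\partial_e^2u$ is nonnegative and harmonic in the ball. It is not identically zero, because the ball lies in $\Cu$. So $\partial_eV(x_1+\rho\mathbf n)\ge c\rho$, and $\partial_eH(\mathbf n)\ge c$. This is a contradiction.
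\end{proof}

\section{Proof of Lemma \ref{l:key}: Energy estimate and compactness}\label{s:key}

\begin{proof}[Proof of Lemma \ref{l:key}]
Put $\kappa=\epsilon^{2/(d+2)}$. Throughout, $\delta$ and $\epsilon$ are small.

\emph{Step 1. (Pointwise bounds)} Since $u$ is convex and Lipschitz, and $\partial\Omega$ is smooth near the ray, $D_z^2W\ge-C$ for each $s$. With (F2), this makes $W(s,\cdot)$ uniformly Lipschitz on $B_{7/8}$. So its supremum on $B_{3/4}$ is at most $C\|W(s,\cdot)\|_{L^2}^{2/(d+2)}$.

By (F4), this $L^2$ norm is at most $C\epsilon$ for $s=0$, for some $s\in(\frac14,\frac12)$, and for some $s\in(\frac34,1)$. Convexity along the lines then gives
\begin{equation}\label{e:half}
|w|\le C\kappa r^2\ \text{ on }T^{t_*}_{3r/4},\qquad w\ge-C\kappa r^2\ \text{ on }T_{3r/4}.
\end{equation}
We claim that
\begin{equation}\label{e:segs}
\osc P\le C\sqrt\kappa\,r\ \text{ and }\ |w|\le C\kappa r^2\quad\text{on affine segments meeting }T_{r/2}.
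\end{equation}
For segments in $\{t\le t_*\}$ this follows from (F3) and Lemma \ref{l:seg}. Any other such segment lies in a leaf, which is contained in $T_{3r/4}$ by (F3). This leaf omits $x_*$, so it contains a point of $\partial\Omega$. Lemma \ref{l:seg} applies to all segments of the leaf issuing from that point, and \eqref{e:segs} follows.

Decrease $S$ to the least number $\ge R$ for which (F3) holds. This number will be $\tilde S$. Put $h=S-R$. By (F2) or \eqref{e:segs}, there is $x\in T_{3r/4}$ within $r$ of the level $S$ with $|w(x)|\le Cr^2$. By (F2) and convexity along the lines, $w\ge-Cr^2$ on $T_r$. The interior $C^{1,1}$ estimate then forces $|Dw(x)|\le Cr$, and so $w\le Cr^2$ on $T_r\cap\{t=S+r\}$. By convexity again,
\begin{equation}\label{e:top}
|w|\le Cr^2\quad\text{on }T_r^{S+r}.
\end{equation}

\emph{Step 2. (Raising the level $R$)} Put $\tilde R=R+c_0h-r$, where $c_0\in(0,\frac14)$ is to be chosen. By (F2), \eqref{e:top} and convexity, $w\le(\delta+Cc_0)r^2$ on $T_r^{\tilde R+r}$.

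Let $x\in T_{r/4}$ lie at the level $\tilde R$, and choose a ball $B=B_{cr}(x)\subset T_{r/2}^{\tilde R+r}$. On $B\setminus\Cu$ we have $w\le C\kappa r^2$ by \eqref{e:segs}. On $B\cap\Cu$ we have $\Delta w=g\ge g_0>0$, because $j(y)>0$. The function $w-\frac{g_0}{2n}|\cdot-x|^2$ is therefore subharmonic on $B\cap\Cu$. It is negative on $\partial B$ once $c_0$ and $\delta$ are small. The maximum principle gives $w(x)\le C\kappa r^2$. With \eqref{e:half} and convexity,
\begin{equation}\label{e:raise}
|w|\le C\kappa r^2\quad\text{on }T_{r/4}^{\tilde R}.
\end{equation}

\emph{Step 3. (A Caccioppoli inequality)} Let $\Psi$ be any smooth generator with $\sum_{i=0}^2r^i|D^i_p(\Psi-\Phi)|\le\kappa r^2$. In this step $q$, $P$, $w$, $W$, $m_z$ and the tubes refer to $\Psi$. Condition (F3) and the bounds \eqref{e:segs}, \eqref{e:top} persist, with slightly changed radii.

Let $\rho\in\{\frac18,\frac1{32}\}$. Take a cutoff $\eta_1(z)$ equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Put $\eta=\eta_1^{2k}$, where the integer $k=k(d)$ is so large that $\kappa^{2k}\le\epsilon^3$. We claim
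\begin{equation}\label{e:cacc}
c\iint\eta|D_zW|^2\,ds\,dz+\int\eta\int W\,dm_z\,dz\le C\big(\|W\|_{3\rho}^2+\epsilon^3\big).
\end{equation}

Regard $\eta$ as a function on $\overline\Omega$ which vanishes off the tube. Let $\chi(t)$ decrease from $1$ to $0$ on $[S,S+r]$, with $|\chi'|\le C/r$, and put $\zeta=\chi^2\eta w$. This function is Lipschitz and vanishes at $x_*$. By (F3), $\chi=1$ on every affine segment which meets the support of $\eta$. So \eqref{e:pi} gives
\[
\int\zeta\,d\sigma=\int\eta(x)[w(\bar x)-w(x)]\,d\pi+\int[\eta(\bar x)-\eta(x)]\,w(\bar x)\,d\pi .
\]

Put $\Lambda=|P(\bar x)-P(x)|/r$. The measure $\pi_x$ has barycenter $x$, and $u$ agrees with an affine function on its support. Hence \eqref{e:breg} shows that the first integral is at most $-cr^2\int\eta(x)\Lambda^2\,d\pi$.

For the second integral, $\Lambda\le C\sqrt\kappa$ by \eqref{e:segs}. So only points $\bar x\in T^S_{3\rho r}$ contribute, and
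\[
|\eta(\bar x)-\eta(x)|\le C\big(\eta(x)^{1/2}\Lambda+\Lambda^{2k}\big)\le C\big(\eta(x)^{1/2}\Lambda+\kappa^k\big).
\]
By Young's inequality, the term containing $\Lambda$ is absorbed by the first integral. The second marginal of $\pi$ is $\sigma^+$, so
\[
\int\zeta\,d\sigma\le C\int_{T^S_{3\rho r}}\big(r^{-2}w^2+r^2\kappa^{2k}\big)\,d\sigma^+\le Cr^{d+2}\big(\|W\|_{3\rho}^2+\epsilon^3\big).
\]
In the last inequality we used Lemma \ref{l:sweep}(ii). We also used \eqref{e:top} on the part $R<t\le S$, whose length is at most $\epsilon^3$.

On the other hand, \eqref{e:sigma} gives
\begin{align*}
\int\zeta\,d\sigma&=\int Dw\cdot D\zeta\,dx+\int\zeta\,d\sigma_q\\
&\ge\frac12\int\chi^2\eta|Dw|^2\,dx-\frac C{r^2}\int_{T^{S+r}_{2\rho r}}w^2\,dx+\int\zeta\,d\sigma_q .
\end{align*}
By \eqref{e:top}, the region $t>R$ contributes $O(r^{d+2}(h+r))$ to the last two terms. The region $t\le R$ contributes $r^{d+2}\int\eta\int W\,dm_z\,dz$ to the last one. Since $|D_zW|\le C|Dw|/r$, this proves \eqref{e:cacc}.

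\emph{Step 4. (Compactness)} We claim that for a suitable $\theta$, and all small $\delta$ and $\epsilon$, there is $\tilde\Phi$ with $|\tilde\Phi-\Phi|\le C\epsilon r^2$ on $I\times B_r(p_0)$ such that the first sum in (F4), computed for $(\tilde\Phi,p_0,\theta r,R)$, is at most $\epsilon/4$. It suffices to show that any sequence of configurations with $\delta,\epsilon\to0$ has a subsequence along which this holds. The constants $\theta$ and $C$ will not depend on the sequence. We suppress its index.

The densities of the measures $m_z$ converge uniformly to that of $m_*$. By Lemma \ref{l:ell}(ii), it follows that
\begin{equation}\label{e:coer}
\int W\,dm_z\ge\int\Pi W\,dm_z+c\|W-\Pi W\|_{L^1(\lambda)} .
\end{equation}
As $\Phi$ is quadratic, $m_z-m_0=O(r)$. So (F4) gives $|\int\Pi W\,dm_z|\le C\epsilon\|W(\cdot,z)\|_{L^2(\lambda)}$. Now \eqref{e:cacc}, with $\Psi=\Phi$ and $\rho=\frac18$, yields
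\[
\int_{B_{1/8}}\Big(\int|D_zW|^2ds+\int|W-\Pi W|\,d\lambda\Big)dz\le C\epsilon^2 .
\]
Since $|W-\Pi W|\le C\delta$, we get $\|W-\Pi W\|_{1/8}=o(\epsilon)$. By Rellich's theorem, along a subsequence
\[
\|W/\epsilon-F\|_{1/8}\to0,\qquad F=F_0(z)+sF_1(z),\qquad F_0,F_1\in H^1(B_{1/8}),
\]
and $\|F\|_{1/8}\le1$. We may also assume that $m_0/\epsilon$ converges, as a functional on affine functions of $s$, to some $\iota$ with $|\iota|\le C$.

For $\varphi=\varphi_0(z)+s\varphi_1(z)$, let $\mathcal L\varphi$ be the restriction of $m_*'[D_z^2\varphi]$ to affine functions. This defines a constant coefficient $2\times2$ system, which satisfies the Legendre--Hadamard condition by Lemma \ref{l:ell}(iii). We show that $\mathcal LF=\iota$, by a version of Minty's trick.

Let $\varphi_0,\varphi_1\in C_c^\infty(\R^d)$ and set
\begin{equation}\label{e:Psi}
\Psi(t,p)=\Phi(t,p)-\epsilon r^2\varphi\Big(\frac{t-a(p_0)}{R-a(p_0)},\frac{p-p_0}r\Big).
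\end{equation}
Since $\epsilon=o(\kappa)$, this generator is eventually admissible in Step 3. We have $q_\Psi=q_\Phi+\epsilon r^2\varphi+o(\epsilon r^2)$. The coordinates $(s,z)$ of $\Psi$ and $\Phi$ differ by a diffeomorphism which preserves $s=0$ and $s=1$ and tends to the identity in $C^1$. Hence $W^\Psi/\epsilon\to F-\varphi$ in $\|\cdot\|_\rho$ for each $\rho<\frac18$.

In passing from $m_0$ to $m^\Psi_z$, the matrix $A$ changes by $-\epsilon D_z^2\varphi+o(\epsilon)$. All other arguments of the density change by $O(r)=o(\epsilon)$. Hence $m_z^\Psi/\epsilon\to\iota-\mathcal L\varphi(z)$ on affine functions, uniformly in $z$.

Inequality \eqref{e:coer} holds for $\Psi$ as well. Insert it in \eqref{e:cacc} with $\rho=\frac1{32}$, discard the nonnegative terms, and divide by $\epsilon^2$. In the limit,
\[
\int\eta\,\langle F-\varphi,\iota-\mathcal L\varphi\rangle\,dz\le C\|F-\varphi\|^2_{3/32},
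\]
with $C$ independent of $\varphi$. After one integration by parts this extends to $\varphi\in H^1(B_{1/8})$. Take $\varphi=F-\varsigma\psi$, where $\psi$ is smooth, affine in $s$ and supported over $B_{1/32}$, and let $\varsigma\to0^\pm$. We obtain $\mathcal LF=\iota$ weakly in $B_{1/32}$.

Interior estimates now give $\|F\|_{C^3(B_{1/64})}\le C$. Let $Q$ be the second order Taylor polynomial of $F$ at $z=0$, so that $\mathcal LQ=\iota$. Define $\tilde\Phi$ by \eqref{e:Psi} with $\varphi=Q$. The computations above are local in $z$, so they apply to $\tilde\Phi$. They show that the first sum in (F4) at scale $\theta r$, divided by $\epsilon$, converges to
\[
\theta^{-2-d/2}\|F-Q\|_\theta\le C\theta .
\]
Fix $\theta<\frac1{100}$ with $C\theta\le\frac18$. This proves the claim.

\emph{Step 5. (Conclusion)} Fix $\delta$ as in Steps 2 and 4, and let $\epsilon$ be much smaller. On $T_r$ we have $|q_{\tilde\Phi}-q_\Phi|\le C\epsilon r^2$ and $|\tilde P-P|\le C\epsilon r$. So \eqref{e:raise} gives the last estimate of the lemma, and with it (F2) at scale $\theta r$. Likewise \eqref{e:segs} gives (F3).

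Replacing $R$ by $\tilde R$ increases the first sum in (F4) by at most $C\sqrt{h+r}\le C\epsilon^{3/2}$, by (F2) at the new scale. That sum is therefore at most $\epsilon/2$. Finally,
\[
\tilde S-\tilde R+\sqrt{\theta r}=(1-c_0)h+r+\sqrt{\theta r}\le(1-c_0)(h+\sqrt r).
\]
So (F4) holds with $(1-c_1)\epsilon$, where $(1-c_1)^3=1-c_0$.
\end{proof}

\section{Proofs of Theorems \ref{t:ex} and \ref{t:plane}}\label{s:ex}

Both proofs use a consequence of the coarea formula. The preimage under $Du$ of an $\Hn^d$-null set meets $\{\operatorname{rank}D^2u\ge d\}$ in a Lebesgue null set.

\begin{proof}[Proof of Theorem \ref{t:ex}]
Let $r_0=(n+1)^{-1/n}$. Let $u^0$ be the radial convex function which vanishes on $B_{r_0}$ and has radial derivative $((n+1)|x|-|x|^{1-n})/n$ outside it. Fix $\varrho_1\in(r_0,1)$, write $\varrho=|x'|$, and consider the half ball with a slight crease
\[
\Omega=\{|x|<1,\ t>\epsilon(\varrho-\varrho_1)_+\}.
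\]
The minimizer is rotationally symmetric, say $u=U(t,\varrho)$. Let $x_c$ be a point of the crease $\{t=0,\ \varrho=\varrho_1\}$, and put $y_c=Du^0(x_c)$. Then $y_c$ is a multiple of $x_c$ by a factor in $(0,1)$. Constants below do not depend on $\epsilon$, which will be small.

\emph{Step 1. (Leaves near the crease are short)} On $\overline\Omega$ we have $\sigma_{u^0}=(n+1)1_{B_{r_0}}dx+O(\epsilon)\,d\Hn^d|_{\partial\Omega}$. The function $w=u-u^0$ satisfies $\int w\,d\sigma\le0$ by minimality. So
\[
\int_\Omega|Dw|^2+(n+1)\int_{\Omega\cap B_{r_0}}u\le C\epsilon\int_{\partial\Omega}|w|\le C\epsilon\Big(\|Dw\|_{L^2}+\int_{\Omega\cap B_{r_0}}u\Big).
\]
Thus $\|w\|_{H^1}\le C\epsilon$, and $w\to0$ uniformly by the Lipschitz bound.

Fix a small $\delta<|y_c-x_c|/2$, and let $\mathcal G=\{x\in\Omega:|Du-y_c|<\delta\}$. The leaves meeting $\mathcal G$ lie near $x_c$, where $u^0$ is uniformly convex, and on them $0<U_\varrho/\varrho<1$. Each lies in a meridian half plane, since $D_{x'}u$ is a nonzero multiple of $x'$. On an affine segment of length $l$ in such a leaf, the squared $L^2$ distance from $w$ to the constants is at least $cl^5$. By the trace inequality in the meridian plane, it is at most $Cl\epsilon^2$. So these leaves have diameter at most $C\sqrt\epsilon$.

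\emph{Step 2. (Good rays in $\mathcal G$ have tips)} Compare the planar result on two ended leaves in \cite{CFZ}. A good ray in $\mathcal G$ without a tip would join the two faces which meet at the crease. Rotating it sweeps out a surface $\Xi$, which cuts off a closed ring $\Theta$ containing the crease. By Lemma \ref{l:good}(iv) no affine segment leaves $\Theta$ through $\Xi$. So \eqref{e:pi} and the divergence theorem give
\[
0=\sigma(\Theta)=|\Theta|-\int_\Xi(Du-x)\cdot\nu_\Theta\,d\Hn^d .
\]
In the meridian plane, $-\nu_\Theta$ is a positive combination of the outer normals $\nu_1,\nu_2$ of the two faces. The atoms of $m_*$ are nonnegative by Lemma \ref{l:good}(iii), and $\Omega$ is convex. Hence $(Du-x)\cdot\nu_i\ge0$ along the ray. The integral over $\Xi$ is then nonpositive, which is a contradiction.

\emph{Step 3. (Some ray has a jump)} Suppose there are no regular rays. Consider the points of $\mathcal G$ where $\Delta u>n+1$. They are bunched, and $D^2u$ has rank at least $d$ there. So almost all of them lie on good rays, which have a tip by Step 2 and have $j=0$ by Theorem \ref{t:main}.

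Parametrize such a ray by arclength. Then $g=n+1-(n-2)U_\varrho/\varrho-\gamma$, where $\gamma$ is the trace of the meridian Hessian. Here $U_\varrho$ is constant, $1/\gamma$ is affine, and $\det A$ is proportional to $\varrho^{n-2}/\gamma$. The concave function $g$ is negative somewhere, vanishes at the tip, and satisfies $\int(t-a)g\det A\,dt=0$. So it has a critical point between two zeros.

At both zeros $3\le\gamma\le n+1$, and by monotonicity the same holds at the critical point. There $|\gamma'|\le C$, so $|(1/\gamma)'|\le C$. As the ray is short, $\gamma$ is comparable to $1$ and $|g''|\le C$ along all of it. Therefore $|g|\le C\epsilon$. From $\int dm_*=0$ we get $(Du-x)\cdot\nu\le C\epsilon^{3/2}$ at the boundary end.

It follows that $|D^2u|\le n+2$ on $\mathcal G$. Since $Du\to Du^0$ locally uniformly, a continuity argument shows that $\mathcal G$ contains $\Omega\cap B_{\delta'}(x_c)$ for a fixed $\delta'>0$. So $Du$ is continuous up to the boundary near $x_c$.

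By Lemma \ref{l:sweep}, the boundary mass of $\sigma$ near $x_c$ is nonnegative and comes, under $\pi$, from points of $\mathcal G$ with $\Delta u>n+1$ on the same leaves. Hence $0\le(Du-x)\cdot\nu\le C\epsilon^{3/2}$ on both faces near $x_c$. The normals $\nu_1,\nu_2$ span the meridian plane and make an angle comparable to $\epsilon$. So $|Du(x_c)-x_c|\le C\sqrt\epsilon$. But $|Du(x_c)-x_c|\ge|y_c-x_c|-\delta>\delta$, a contradiction for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}]
On a good ray, $g_*=3-(1+\xi^2)/A(t)$ is monotone. Suppose there is a tip and $g_*(b)=0$. Then $g_*$ has one sign, and $\int(t-a_*)\,dm_*=0$ forces $g_*\equiv0$. Thus $N=0$ and the ray is stray. With Theorem \ref{t:main}, this gives the first assertion.

Conversely, on a good stray ray we may test $m_*$ with the convex function $-g_*$. We find $g_*\equiv0$. So $\Delta u=3$ along the ray, and $\phi_1''(p_*)=0$.

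Next we check that almost every point lying on a ray lies on a good one. Where $D^2u\ne0$ this follows from the coarea formula. If $D^2u=0$ at one relative interior point of a ray, then by convexity $D^2u=0$ at all of them. On the union of the relative interiors of such rays, $\sigma=3\,dx$. By Lemma \ref{l:sweep}, apart from the leaf containing $x_*$, this mass must come from $\sigma^-$ on the same set. So the union has zero area.

Now let $\partial\Omega$ be analytic, with arclength parametrization $\gamma(s)$. Suppose the stray rays have positive area. Then good stray rays fill a set of labels $p$ of positive measure in one chart. We may assume that the chart agrees on this set, to second order, with a $C^2$ generator. The entry point into $\Omega$ is a local $C^1$ diffeomorphism of $p$.

We obtain a nonempty perfect set $E$ of parameters, and $C^1$ functions $y(s)$ and $\omega(s)$, which for $s\in E$ give the product and the unit normal of the ray issuing from $\gamma(s)$. On $E$,
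\[
\omega'=0,\qquad y'=3(\gamma'\cdot\omega)\,\omega,\qquad \mathcal N:=(y-\gamma(s))\cdot\nu(\gamma(s))=0 .
\]
Consider the analytic vector field $X=\partial_s+3(\gamma'(s)\cdot\omega)\,\omega\cdot\partial_y$ in the variables $(s,\omega,y)$. Repeated differentiation along $E$ shows that $X^k\mathcal N=0$ at $(s,\omega(s),y(s))$, for all $k$ and all $s\in E$. By analyticity, $\mathcal N$ vanishes on the whole integral curve of $X$ through one such point $(s_0,\omega_0,y_0)$. This says that the vector field
\[
x\mapsto y_0+3\big((x-\gamma(s_0))\cdot\omega_0\big)\,\omega_0-x
\]
is tangent to all of $\partial\Omega$. That is impossible, since its divergence is $1$.

So the stray rays have zero area. Since $\det A>0$ along good rays, the good stray rays also correspond to a null set of products.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{l:sweep} and \ref{l:good}}

\begin{proof}[Proof of Lemma \ref{l:sweep}]
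Minimality gives $\int u\,d\sigma=0$, and $\int\zeta\,d\sigma\ge0$ for nonnegative Lipschitz convex $\zeta$. Also $\sigma(\overline\Omega)=|\Omega|$. So the barycenter $x_*$ of $\sigma$ lies in $\overline\Omega$. Subtracting a support at $x_*$ shows that $\int\zeta\,d\sigma\ge|\Omega|\zeta(x_*)$ for all Lipschitz convex $\zeta$.

Strassen's theorem \cite{Str} says that two measures in convex order on a compact convex set are the marginals of a martingale coupling. This provides $\pi$. Then
\[
0=\int u\,d\sigma=|\Omega|u(x_*)+\int[u(\bar x)-u(x)]\,d\pi ,
\]
and both terms are nonnegative. So $u(x_*)=0$ and equality holds in Jensen's inequality, which is (i).

The upper bounds in (ii) follow from convexity and the Lipschitz bound. At almost every $x\in\partial\Omega$, the function $u$ is differentiable relative to $\overline\Omega$, and its gradient is the trace of $Du$. The measure $\pi_x$ lives on the tangent plane to $\partial\Omega$ at $x$, at points $\bar x$ where $u$ touches its tangent at $x$. At such points $(Du(\bar x)-\bar x)\cdot\nu\le(Du(x)-x)\cdot\nu$. So negative boundary mass could only be sent to points where $\sigma$ is negative. This is impossible, which proves (ii).

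For (iii), let $O$ be the open set of points whose product is nonzero and whose leaf misses $\partial\Omega$. Let $U\subset O$ be the preimage under $Du$ of a small closed ball. It is a compact union of leaves. The difference between the mean of $u$ on $B_\rho(x)$ and $u(x)$ is convex along each of these leaves. Dividing by $\rho^2$ and taking an upper limit, we get a bounded representative of $\Delta u$ which is convex along them. By \eqref{e:pi} and Jensen's inequality,
\[
0\le\int_U(\Delta u-n-1)\,d\sigma=-\int_U(\Delta u-n-1)^2\,dx .
\]
So $u$ is analytic in $O$. A nontrivial leaf in $O$ could then be prolonged, so $O\subset\Cu$. Finally $\sigma^+(\{u=0\})\ge|\Omega|$, so $\{u=0\}$ is not a single point. Thus $O=\Cu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:good}]
Each $y\in\Sigma$ has a chart for which $t_1$ and $t_2$ are interior to the range of $t$ on $K_y$. Fix the chart and consider these products, with $y\neq0$. If $p$ denotes the last $d$ components of $y$, then $\ell_y=p\cdot x'-\Phi^u(t,p)$. So $y=(-\phi_1^u(p),p)$ lies on a Lipschitz graph. The slice of $K_y$ at the level $t_i$ is the subdifferential of $u^*(t_i,\cdot)$ at $p$.

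We use the theorems of Alexandrov, Lusin and Whitney. Up to a null set, the labels $p$ split into countably many compact sets $E$, on each of which $\Phi^u$ has a second order expansion that agrees with the one of a $C^2$ function $\Phi=\phi_0+t\phi_1$. A convex set with a one point slice at an interior level is a segment. So for $p\in E$,
\[
K_y=\{(t,D_p\Phi(t,p)):a(p)\le t\le b(p)\}.
\]
We may assume that $a$ and $b$ are continuous on $E$, and that each of the two ends lies always in $\Omega$ or always on $\partial\Omega$. By Lemma \ref{l:sweep}(iii), after reversing $t$ if necessary, the end $a$ lies on $\partial\Omega$. We consider only density points of $E$.

For $a<t<b$ we have $D_{x'}u(t,D_p\Phi(t,p))=p$ on $E$. Since $Du$ is locally Lipschitz, $A=D_p^2\Phi$ is invertible there. It is nonnegative at $t_1$, so it is positive definite on $(a,b)$. Thus $\Phi$ locally generates a ruled function $q$, and $D^2u=D^2q$ almost everywhere on these rays.

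Suppose $\det A=0$ at one of the ends, for a set of labels of positive measure. The entry point of a line into an open convex set is a locally Lipschitz function of the line. As a function of $p$, its differential is singular where $A$ is. So by the area formula, those of these ends which lie on $\partial\Omega$ form an $\Hn^d$-null set, and $\sigma^+$ does not charge the ends. Along each of the rays $g\to-\infty$ at the end in question. Let $U$ be the union of the maximal end pieces on which $g<0$. Then $\sigma^+(U)=0<\sigma^-(U)$. But for $x\in U\cap\Omega$, the measure $\pi_x$ lives on the ray of $x$ and has barycenter $x$, so $\pi_x(U)>0$. This is a contradiction.

Hence $A>0$ on $[a,b]$ for almost every $p$. By the area formula, for almost every $p$ the ends also avoid any given null subset of $\partial\Omega$. This proves (i).

For (ii), work in the tube of radius $r$ about such a ray. Each label there is within $o(r)$ of a point of $E$. The corresponding support of $u$ gives $u\ge q-o(r^2)$. On $\partial\Omega$ and on the slice $\{t=b'\}$, the function $u-q$ is semiconvex in $x'$ and vanishes on an $o(r)$-dense set. So it is at most $o(r^2)$ there. Convexity along the lines of $q$ extends this bound to the region in between. Since $q-q_*=o(r^2)$, (ii) follows. If there is no tip, the same argument applies up to both ends.

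In particular $u-\ell_y=O(|x-x_0|^2)$ at each end $x_0\in\partial\Omega$. So $u-\ell_y$ vanishes on any affine segment through $x_0$, which gives (iv). It also shows that the trace of $Du$ at $x_0$ is $y$.

Finally, let $U$ be the union of these rays over a Borel set of labels. By (iv), \eqref{e:pi} and Jensen's inequality, $\int_U\beta(t)\,d\sigma\ge0$ for every convex $\beta$. By the area formula, this integral equals $\iint\beta\,dm\,dp$. Varying the set of labels, and letting $\beta$ run through a countable dense family, we obtain (iii).
\end{proof}

\end{document}
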